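\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\pp}{\mathfrak p}\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\begin{document}
\title{Degree-free lower bounds for the digit changes of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known power lower bounds for the digits of an algebraic number have exponents that tend to $0$ as the degree grows. We remove this dependence for all numbers outside a proper subspace of any real number field. Let $\beta$ be a Pisot or Salem number. If $1,\xi_1,\dots,\xi_{d-1}$ is a basis of a real number field over $\Q(\beta)$, with $d\ge2$, then the first $N$ digits of the $\beta$-expansions of the $\xi_i$ contain together at least $N^{1/6-o(1)}$ digit changes, whatever $d$ is. For $r$ independent numbers in a field of degree $d$ the exponent is at least $r/(12d)$. For a single number we replace the degree by the dimension of the span of its conjugates, which can be exponentially smaller. The proofs use an interpolation determinant, which is shown to be nonzero by means of the Frobenius map modulo a large prime.
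\end{abstract}

\section{Introduction}
We write $\lfloor x\rfloor$, $\lceil x\rceil$ and $\{x\}$ for the floor, ceiling and fractional part of $x$, and $\OO_F$ for the ring of integers of a number field $F$. For a power series $f(X)=\sum_{n\ge0}t_nX^n$ and a set $S$ of nonnegative integers, put
\[
S(f):=\{n\mid t_n\neq0\},\qquad \lambda(S;N):=\operatorname{Card}(S\cap[0,N)).
\]
A series with algebraic coefficients has \emph{polynomial growth} if, for some $A$, all conjugates of $t_n$ have modulus at most $(n+2)^A$. A real algebraic integer $\beta>1$ is a Pisot or Salem number if its other conjugates lie in the closed unit disc. The integers $b\ge2$ are examples.

Borel conjectured that algebraic irrational numbers are normal in every integer base. A modest consequence would be that a series with few nonzero terms cannot have an algebraic irrational value at $b^{-1}$. Bugeaud \cite{Bu1} raised the corresponding question at arbitrary algebraic points, where the case of lacunary series is due to Corvaja and Zannier \cite{CZ}. Kaneko \cite{K4} and Kaneko, Oshima and Tsurumaki \cite{KOT} proved algebraic independence for certain series with $N^{o(1)}$ terms, evaluated at reciprocals of Pisot and Salem numbers.

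The restriction to $N^{o(1)}$ terms has a single cause. The exponent in the lower bounds for $\lambda(S(f);N)$ depends on the degree of the value, as the exponent in Liouville's inequality does. One would like an exponent independent of the degree. In this paper we obtain one outside a proper subspace of each number field, and we bound the dimension of that subspace. The coefficients may have arbitrary signs. We do not show that the subspace is trivial. In particular, we do not settle the transcendence of $\sum_m b^{-\lfloor m^\rho\rfloor}$.

Section 2 recalls earlier bounds, and Section 3 contains the main results. In Section 4 we state two criteria. The main results are deduced from them in Section 5, and the criteria are proved in Section 6.

\section{Known results on nonzero digits and digit changes}
Bailey, Borwein, Crandall and Pomerance \cite{BBCP} proved that an algebraic irrational number of degree $d$ has $\gg N^{1/d}$ nonzero digits among its first $N$ binary digits. Effective versions in all integer bases are in \cite{AF,Bu2}. Kaneko extended the method as follows.

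\begin{thm}[\cite{K3}]\label{known}
Let $\beta$ be a Pisot or Salem number, and let $f$ be a nonpolynomial series with bounded nonnegative integer coefficients. If $f(\beta^{-1})$ is algebraic of degree $d$ over $\Q(\beta)$, then $\lambda(S(f);N)\gg (N/\log N)^{1/d}$.
\end{thm}

These proofs need nonnegative coefficients, so that no cancellation occurs in the powers of $f$. Signs appear as soon as one counts digit changes. Let $\{\xi\}=\sum_{n\ge1}s_n\beta^{-n}$ be the greedy $\beta$-expansion, and put
\[
\ch_\beta(\xi;N):=\operatorname{Card}\{1\le n<N\mid s_n\ne s_{n+1}\}.
\]
Up to an error of $1$, this counts the nonzero terms of index less than $N$ in
\begin{equation}\label{changes}
(\beta-1)\{\xi\}=s_1+\sum_{n\ge1}(s_{n+1}-s_n)\beta^{-n}.
\end{equation}
Using the quantitative Subspace Theorem, Bugeaud and Evertse \cite{BE} proved
\[
\ch_b(\xi;N)\gg(\log N)^{3/2}(\log\log N)^{-1/2}
\]
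for every algebraic irrational $\xi$. See \cite{Bu1} for other bases. Kaneko \cite{K1,K2} obtained power bounds, with exponents depending on the degree, under a divisibility condition on the minimal polynomial that excludes algebraic integers.

\section{Main results}
Except in Corollary \ref{anybase}, $\beta$ is a Pisot or Salem number in this section, and $K_0:=\Q(\beta)$. All lower bounds hold for sufficiently large $N$. The implied constants may depend on $\beta$ and on the series.

\subsection{Results on several numbers}
\begin{thm}\label{main}
Let $f_1,\dots,f_r\in\Z[[X]]$, $r\ge1$, have polynomial growth. Suppose that the numbers $\xi_i=f_i(\beta^{-1})$ are algebraic and that $1,\xi_1,\dots,\xi_r$ are linearly independent over $K_0$. Put
\[
d:=[K_0(\xi_1,\dots,\xi_r):K_0],\qquad l:=\lceil (d-1)/r\rceil.
\]
Then
\[
\lambda\bigl(S(f_1)\cup\dots\cup S(f_r);N\bigr)\gg\left(\frac N{(\log N)^3}\right)^{1/(6l)}.
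\]
In particular, if $r=d-1$, the exponent is $1/6$ for every $d$.
\end{thm}

\begin{cor}\label{subspace}
Let $K$ be a real number field of degree $d\ge2$ over $K_0$. For $\kappa>0$, let $V_\kappa$ be the $K_0$-span of all $\xi\in K$ with $\ch_\beta(\xi;N)=O(N^\kappa)$. Then
\[
\dim_{K_0}V_\kappa\le 1+12\kappa(d-1).
\]
Moreover, $V_\kappa\neq K$ if $\kappa<1/6$.
\end{cor}

Many natural families meet every proper subspace in a finite set. We give two examples.

\begin{cor}\label{families}
Let $0<\kappa<1/6$. In each of the following families, all but finitely many members $\xi$ satisfy $\limsup_{N\to\infty}\ch_\beta(\xi;N)/N^\kappa=\infty$.
\begin{enumerate}
\item The positive powers of a real algebraic number $\eta\notin K_0$, provided that no quotient of two distinct conjugates of $\eta$ over $K_0$ is a root of unity.
\item The units of a real number field $K\ne\Q$ whose only proper subfield is $\Q$, when $\beta$ is an integer.
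\end{enumerate}
\end{cor}

\subsection{Results on a single series}
\begin{thm}\label{single}
Let $f\in\Z[[X]]$ have polynomial growth. Suppose that $\xi=f(\beta^{-1})$ is algebraic and not in $K_0$. Let $s$ be the dimension of the $\Q$-span of the differences of the conjugates of $\xi$ over $K_0$. Then
\[
\lambda(S(f);N)\gg\left(\frac N{(\log N)^3}\right)^{1/(3s+3)}.
\]
\end{thm}

For example, let $\xi=\sqrt{p_1}+\dots+\sqrt{p_s}$, where the $p_i$ are distinct primes. For the nonzero digits of $\xi$ in an integer base, the bounds of Section 2 give the exponent $2^{-s}$. Theorem \ref{single} gives $1/(3s+3)$, and it applies to digit changes as well.

The method also gives a partial result in bases that are neither Pisot nor Salem.

\begin{cor}\label{anybase}
Let $\beta>1$ be any real algebraic integer. Let $f$ be a nonpolynomial series of polynomial growth with nonnegative integer coefficients. Suppose that $\liminf_{N\to\infty}\lambda(S(f);N)/N^\eps=0$ for all $\eps>0$. Then $f(1/\beta')$ is transcendental for at least one conjugate $\beta'$ of $\beta$ with $|\beta'|>1$.
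\end{cor}

\section{Criteria for series with algebraic values}
Let $F$ be a number field and $\beta\in\OO_F$. An embedding $\iota\colon F\to\mathbb C$ is \emph{expanding} if $|\iota\beta|>1$. We assume that one exists. Let $\Lambda\subset\OO_F$ be an additive group of rank $s\ge1$. We identify it with $\Z^s$ and use the Euclidean length on it.

Let $g(X)=\sum c_nX^n\in\OO_F[[X]]$ have polynomial growth. We assume that for each expanding $\iota$ there is $\theta_\iota\in\Lambda$ with
\begin{equation}\label{hyp}
\sum_{n\ge0}\iota(c_n)\iota(\beta)^{-n}=\iota(\theta_\iota).
\end{equation}
Put
\[
S:=S(g),\qquad u(w):=\sum_{n\le w}c_n\beta^{-n}\in F.
\]

\begin{thm}\label{crit}
If the $\theta_\iota$ are not all equal, then
\[
\lambda(S;N)\gg\bigl(N/(\log N)^3\bigr)^{1/(3s+3)}.
\]
\end{thm}

Thus the exponent depends only on the rank of $\Lambda$. Theorem \ref{crit} follows from the next result, which says that a sparse series satisfying \eqref{hyp} is nearly self-similar modulo a large prime.

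\begin{thm}\label{cong}
There is a constant $C_0\ge1$, depending only on $F,\beta,\Lambda,g$, with the following property. Let $k$ be a positive integer, $0<\delta\le1/C_0$ and $H:=1/(k\delta^2)$. Let $\pp\subset\OO_F$ be a prime ideal of prime norm $p\ge C_0$ that contains no nonzero element of $\Lambda$ of length at most $H$. Suppose that
\[
C_0H(\log p)^2\le W\le p^2,\qquad \lambda(S;2pW)\le k.
\]
Let $\mathcal D\subset[1.1W,1.9W]$ be a set whose consecutive elements have ratio at least $e^{4\delta}$. Suppose that for every $w\in\mathcal D$ the intervals $[w,e^{4\delta}w)$ and $[pw,e^{4\delta}pw)$ are disjoint from $S$, and
\[
u(w)\not\equiv u(pw)\pmod\pp.
\]
Then $\operatorname{Card}\mathcal D\le C_0k$.
\end{thm}

We take $C_0$ so large that $\beta\notin\pp$, so the congruence makes sense.

In the proof, many truncations $u(w)$ form the coordinates of a single vector $x$. We interpolate at $p$ points of $\Lambda$, placed on a line, and at their translates by $x$. These $p$ points form a set that is nearly invariant under each $\theta_\iota$. Hence the $2p$ points nearly coincide in pairs at every expanding embedding, which makes the determinant small. Modulo $\pp$, the same $p$ points form a group, and this lets us prove that the determinant is nonzero.

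Several ingredients come from elsewhere. The use of many weighted approximations at once goes back to Roth \cite{Ro}, and interpolation determinants go back to Laurent \cite{La}. We recall that weighted determinants, with widely separated weights, also appear in OpenAI's 2026 preprint on the irrationality exponent of $\pi$. Nearly invariant sets play a similar part in the theory of moving targets \cite{RV}. Frobenius arguments are a familiar tool for interpolation at multiple points; see for instance \cite{PS}.

\section{Proof of main results}
In this section $F\subset\mathbb C$ is a Galois number field containing all the algebraic numbers in question. We regard its embeddings as automorphisms. If $\beta$ is a Pisot or Salem number, the expanding ones are those that fix $K_0$.

\subsection{Proof of results on several numbers}
We use the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. Let $K/K_0$ be a finite separable extension, let $U,V$ be nonzero $K_0$-subspaces of $K$, and let $UV$ be the span of all products. Then $K'=\{x\in K\mid xUV\subset UV\}$ is an intermediate field, and
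\begin{equation}\label{kneser}
\dim UV\ge\dim U+\dim V-\dim K'.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the $K_0$-span of $1,\xi_1,\dots,\xi_r$, and let $K$ be the field it generates. We claim that $V^l$ contains a field $K'\supsetneq K_0$. Suppose not. Since $1\in V^j\subset V^l$, the stabilizer of each $V^j$ with $j\le l$ is $K_0$. Then \eqref{kneser} gives $\dim V^l\ge lr+1\ge d$. So $V^l=K$, a contradiction.

Let $\eta_1,\dots,\eta_e$ be a basis of $K'$ over $K_0$. Each $\eta_j$ equals $h_j(\beta^{-1})$, where $h_j$ is a polynomial of degree at most $l$ in $f_1,\dots,f_r$ with coefficients in $K_0$. The matrix $(\tau\eta_j)$, where $\tau$ runs over the $K_0$-embeddings of $K'$, is invertible. So there are $\omega_j\in F$ such that $\sum_j\omega_j\tau(\eta_j)$ is $1$ for the identity and $0$ for every other $\tau$.

Put $g:=q\sum_j\omega_jh_j$, where the positive integer $q$ clears denominators. For an expanding $\iota$, the left side of \eqref{hyp} is
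\[
q\sum_j\iota(\omega_j)\eta_j=\iota\Bigl(q\sum_j\omega_j\iota^{-1}(\eta_j)\Bigr)\in\{0,q\},
\]
and both values occur. Theorem \ref{crit} with $\Lambda=\Z$ gives $\lambda(S(g);N)\gg(N/(\log N)^3)^{1/6}$. Finally,
\[
\lambda(S(g);N)\le\Bigl(1+\lambda\bigl(\textstyle\bigcup_iS(f_i);N\bigr)\Bigr)^l.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{subspace}]
Choose a basis $1,\xi_1,\dots,\xi_r$ of $V_\kappa$ with $\ch_\beta(\xi_i;N)=O(N^\kappa)$. We may assume that $r\ge1$. Applying Theorem \ref{main} to the series \eqref{changes}, we get
\[
\kappa\ge\frac1{6\lceil(d-1)/r\rceil}\ge\frac r{12(d-1)}.
\]
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{families}]
In the first case let $K=K_0(\eta)$. By Corollary \ref{subspace}, there is $\omega\in K^\times$ with $\operatorname{Tr}_{K/K_0}(\omega V_\kappa)=0$. The sequence $\operatorname{Tr}_{K/K_0}(\omega\eta^j)$ is a nonzero nondegenerate linear recurrence. It has finitely many zeros by the Skolem--Mahler--Lech theorem \cite{Le}.

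In the second case we use Schmidt's theorem \cite{Sc}. Suppose that the $\Q$-span of a finitely generated subgroup of $K$ contains no set $\mu K'$, where $\mu\neq0$ and $K'$ is a subfield that is neither $\Q$ nor imaginary quadratic. Then the subgroup has only finitely many elements of any given norm. This applies to $V_\kappa\cap\OO_K$.
\end{proof}

\subsection{Proof of results on a single series}
\begin{proof}[Proof of Theorem \ref{single}]
Let $q$ be a positive integer with $q\xi\in\OO_F$, and put $g:=q(f-\xi)$. Then \eqref{hyp} holds with $\theta_\iota=q(\iota^{-1}\xi-\xi)$. These numbers are not all equal, and they generate a group of rank $s$. Apply Theorem \ref{crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anybase}]
Suppose that all the values are algebraic. Then \eqref{hyp} holds with $\Lambda=\OO_F$ and $g=qf$ for some positive integer $q$. By Theorem \ref{crit}, all the $\theta_\iota$ equal $\theta:=g(1/\beta)$.

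For infinitely many $N$ there is a nonnegative integer $t\le N$ such that $(t,t+\sqrt N]$ is disjoint from $S$. The conjugates of the algebraic integer $\beta^t(u(t)-\theta)$ have modulus at most $N^{O(1)}$. At the expanding embeddings they have modulus at most $N^{O(1)}|\iota\beta|^{-\sqrt N}$. Taking the norm gives $u(t)=\theta$ for large $N$. This is impossible, since the tail of $g(1/\beta)$ is positive.
\end{proof}

\section{Proof of the criteria}
\subsection{Proof of Theorem \ref{crit}}
We assume Theorem \ref{cong}. Let $k$ be a large integer. With a small constant $c>0$ and a large constant $C$, put
\[
\delta:=ck^{-2},\quad H:=\frac1{k\delta^2}=\frac{k^3}{c^2},\quad P:=CH^s\log H,\quad W_0:=2C_0H(\log2P)^2.
\]
Let $\tau_j:=W_0e^{4j\delta}$. We consider the indices $0\le j\le C'/\delta$, where $C'$ is a large constant. Put $N:=8e^{4C'}PW_0$, so that $N\ll k^{3s+3}(\log k)^3$. It suffices to derive a contradiction from $\lambda(S;N)\le k$.

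Call $j$ \emph{clean} if $[\tau_j,\tau_{j+1})$ is disjoint from $S$. At most $k$ indices are not clean. Write $U_j:=u(\tau_j)$.

\begin{lem}\label{cut}
There is $j_0\in[1/\delta,(C'-1)/\delta]$ such that $U_j\ne U_{j''}$ for all clean $j\le j_0<j''$.
\end{lem}
\begin{proof}
Suppose first that $j<j'<j''$ are clean and $U_j=U_{j''}$. Consider the algebraic integer
\[
\beta^{\lfloor\tau_{j'}\rfloor}(U_{j'}-U_j)=\beta^{\lfloor\tau_{j'}\rfloor}(U_{j'}-U_{j''}).
\]
By the left side, its modulus is at most $W_0^{O(1)}$ at nonexpanding embeddings. By the right side, its modulus is at most $W_0^{O(1)}|\iota\beta|^{-4\delta W_0}$ at expanding ones. Since $\delta W_0\ge k$, it vanishes. Hence the level sets of $U$ are intervals in the ordered set of clean indices.

It remains to show that $U_{j_1}\ne U_{j_2}$ for clean $j_1\in[1/\delta,2/\delta]$ and $j_2\in[(C'-2)/\delta,(C'-1)/\delta]$. Suppose that they are equal, and let $\iota$ be expanding. All conjugates of the algebraic integer $\beta^{\lfloor\tau_{j_1}\rfloor}(U_{j_1}-\theta_\iota)$ have modulus at most $e^{O(W_0)}$. Its image under $\iota$ has modulus at most $e^{O(W_0)}|\iota\beta|^{-\tau_{j_2}/2}$. The implied constants do not depend on $C'$, so the number vanishes if $C'$ is large. Then all $\theta_\iota$ equal $U_{j_1}$, contrary to the hypothesis.
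\end{proof}

Let $\nu:=2\lfloor C_0k\rfloor+2$. Pair the $\nu$ largest clean indices $\le j_0$ with the $\nu$ smallest clean indices $>j_0$. The corresponding intervals $[\tau_j,\tau_{j+1})$ lie in an interval $[\tau_-,\tau_+)$ with $\tau_-\ge W_0$ and
\[
\mu:=\log(\tau_+/\tau_-)=8\delta(\nu+k+1)=O(c/k).
\]

By Chebotarev's theorem, $\gg_F P/\log P$ primes $p\in[P,2P]$ split completely in $F$. Choose an ideal $\pp$ above each of them. We discard three kinds of primes.
\begin{enumerate}
\item Those for which $\pp$ contains a nonzero element of $\Lambda$ of length at most $H$. Each such element has norm $H^{O(1)}$, so there are $O(H^s)=O(C^{-1}P/\log P)$ such primes.
\item Those for which $[p\tau_-,p\tau_+)$ meets $S$. They lie in at most $k$ intervals of length $4\mu P\ge\sqrt P$. By the Brun--Titchmarsh inequality \cite{MV}, an interval of length $y>1$ contains at most $2y/\log y$ primes. So there are $O(cP/\log P)$ such primes.
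\item Those for which $U_j\equiv U_{j''}\pmod\pp$ for at least half of the pairs. Each difference $U_{j''}-U_j$, multiplied by a suitable power of $\beta$, is a nonzero algebraic integer of norm at most $e^{O(\mu W_0)}$. Since $\mu W_0\ll k^2(\log k)^2$, there are $o(P/\log P)$ such primes.
\end{enumerate}
If $c$ is small and $C$ is large, some prime $p$ remains. The function $u$ is constant on $[p\tau_-,p\tau_+)$. Therefore each incongruent pair contains an index $j$ with $u(\tau_j)\not\equiv u(p\tau_j)\pmod\pp$. We obtain more than $C_0k$ such points $\tau_j$. This contradicts Theorem \ref{cong} with $W=\tau_-/1.5$. \qed

\subsection{Proof of Theorem \ref{cong}}
Unless stated otherwise, implied constants depend only on $F,\beta,\Lambda,g$, and not on $C_0$. We take $C_0$ sufficiently large. Put $\nu:=\operatorname{Card}\mathcal D$. Since $\nu\le1/\delta$, we may assume that $k\delta\le1$. Then $C_0\le H\le p$, the second inequality because $p\Lambda\subset\pp$.

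\begin{lem}\label{folner}
There is a complete residue system $\mathcal A\subset\Lambda$ modulo $\pp$, with elements of length $O(p)$, such that for every expanding $\iota$,
\[
\operatorname{Card}\bigl(\mathcal A\cup(\mathcal A+\theta_\iota)\bigr)\le p\bigl(1+O(1/H)\bigr).
\]
\end{lem}
\begin{proof}
The lattice $\Lambda\cap\pp$ has index $p$ in $\Z^s$. Its closed Voronoi cell $\mathcal V$ is convex and has volume $p$. It lies in $[-p,p]^s$ and contains the ball of radius $H/2$ about $0$. Choose $\mathcal A\subset\mathcal V$. The unit cubes centred at the points of $\mathcal A\cup(\mathcal A+\theta_\iota)$ lie in $(1+O(1/H))\mathcal V$. Compare volumes.
\end{proof}

\paragraph{The variables.}
Put
\[
L:=\log p,\quad M:=\lceil HL^2\rceil,\quad\rho:=L/M,\quad J:=\lfloor\delta/\rho\rfloor,\quad\eps:=J\rho,\quad y_i:=We^{i\rho}.
\]
Then $\rho L\le1/H$, $J\ge100$, $\delta/2\le\eps\le\delta$ and $y_M=pW$.

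Call $i\in\{0,\dots,M-1\}$ \emph{free} if $(y_i,(1+\eps)y_i]$ is disjoint from $S$. Let $\mathcal I$ consist of the free indices and the multiples of $J$ in $[0,M)$. Write $i^+$ for the successor of $i$ in $\mathcal I\cup\{M\}$. Each element of $S$ makes at most $J$ consecutive indices nonfree. So $\mathcal I$ has at most $k$ nonfree elements. Moreover, $i^+-i\le J$ always, and $i^+-i=1$ with at most $2k$ exceptions.

To each $w\in\mathcal D$ attach the least $i$ with $y_i\ge w$. Let $\mathcal B$ be the set of these $\nu$ indices. They are at least $3J$ apart and lie in $[3J,J_1-3]$, where $J_1:=\lfloor(\log2)/\rho\rfloor$. For $i\in\mathcal B$, both $i$ and $i+1$ are free, the interval $(py_i,(1+\eps)py_i]$ is disjoint from $S$, and
\begin{equation}\label{discord}
u(py_i)\not\equiv u(y_{i+1})\pmod\pp.
\end{equation}
Let $\mathcal C$ be the set obtained from $\{0,\dots,J_1-1\}$ by deleting the open intervals $(i-J,i)$ for $i\in\mathcal B$.

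We use the following variables. Each variable $\alpha$ has a weight $w_\alpha$ and a value $x_\alpha\in F$.
\[
\begin{array}{l|c|c}
\text{variable}&\text{weight}&\text{value}\\\hline
X_i\ \ (i\in\mathcal I\setminus\mathcal B)&y_i&u(y_i)\\
X_i\ \ (i\in\mathcal B)&py_i&u(py_i)\\
Y_j\ \ (j\in\mathcal C\setminus\mathcal B)&py_j&\beta^{-\lfloor(1+\eps)py_j\rfloor}
\end{array}
\]
Their number $m$ satisfies $m\le2M\le W$. From now on $w$ and $x$ denote the vectors $(w_\alpha)$ and $(x_\alpha)$. Define a second system of weights by
\[
d_\alpha:=d^0_\alpha+C_1L,\qquad
d^0_\alpha:=\begin{cases}w_\alpha&\text{for the }X_i,\\(1+\eps)w_\alpha&\text{for the }Y_j.\end{cases}
\]
The constant $C_1$ is fixed in Lemma \ref{lower}, independently of $C_0$. If $C_0\ge2C_1$, then
\begin{equation}\label{tilt}
C_1L\le\rho w_\alpha\quad\text{for all }\alpha.
\end{equation}

\paragraph{The determinant.}
Let $\mathbf 1$ be the vector with $X$-coordinates $1$ and $Y$-coordinates $0$. The $2p$ points
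\[
z(a,c):=a\mathbf 1+cx\qquad(a\in\mathcal A,\ c\in\{0,1\})
\]
are distinct modulo $\pp$. Let $T\to\infty$, with everything else fixed. Put
\[
\Gamma:=\{e\in\Z_{\ge0}^m\mid w\cdot e\le T\},\qquad n:=2p\operatorname{Card}\Gamma,\qquad\sigma:=T/(m+1).
\]
For a set $E\subset\Z_{\ge0}^m$ of $n$ exponents, let
\[
\Delta(E):=\det\left(\binom fe z(a,c)^{f-e}\right).
\]
The rows are indexed by $(a,c,e)$ with $e\in\Gamma$, and the columns by $f\in E$. An entry is $0$ unless $e\le f$ coordinatewise.

For a multiset $E$ of $n$ exponents, put $\bar E:=(n\sigma)^{-1}\sum_{f\in E}f$. Let $E_0$ consist of $2p$ copies of $\Gamma$. The formula for the centroid of a simplex gives $(\bar E_0)_\alpha=1/w_\alpha+o(1)$. For a real vector we write $|\cdot|$ for the sum of its coordinates.

\begin{lem}\label{pack}
Fix $R>0$ and a vector $\kappa$ with positive coordinates. If $E'$ is a multiset of $n$ exponents, each occurring at most $2p/R$ times, then
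\[
\kappa\cdot\bar E'\ge m+\log R+\sum_\alpha\log(\kappa_\alpha/w_\alpha)-o(1).
\]
\end{lem}
\begin{proof}
The sum is least when $E'$ fills a simplex $\kappa\cdot f\le T'$. Comparing volumes gives $T'/T\ge(R\prod\kappa_\alpha/w_\alpha)^{1/m}-o(1)$. On that simplex, the mean of $\kappa\cdot f$ is asymptotic to $mT'/(m+1)$. Now use $me^{t/m}\ge m+t$.
\end{proof}

The next two lemmas give opposite bounds for $d\cdot(\bar E-\bar E_0)$.

\begin{lem}\label{upper}
For large $T$ there is a set $E$, with exponents of size $O(T)$, such that $\Delta(E)\ne0$, $|\bar E|\le3$ and
\[
d\cdot(\bar E-\bar E_0)\le L+(1+\eps)\log2-\tfrac13\nu\eps^2+O(1/H)+o(1).
\]
\end{lem}
\begin{proof}
We work over $\OO_F/\pp=\F_p$. Let $\mathcal J$ be the $n$-dimensional space of Taylor expansions at the $2p$ points, truncated above $w$-weight $T$. We construct polynomials that span $\mathcal J$.

\emph{Step 1: reduction to two points.} Put $q_i:=1$ for $i\in\mathcal B$ and $q_i:=p$ for $i\in\mathcal I\setminus\mathcal B$. Define
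\[
\Phi_i:=X_i^{q_i}-X_{i^+}^{q_{i^+}}\qquad(i\in\mathcal I),
\]
where $X_M^{q_M}$ means $X_0^{p^2}$. The two terms have weights $py_i<py_{i^+}$. Let $Z$ be the $m$-tuple formed by the $\Phi_i$ and the $Y_j$. Let $\omega$ be the corresponding vector of the numbers $py_i$ and $py_j$.

The entries of $Z$ are additive polynomials that vanish on $\F_p\mathbf 1$. Hence $Z(z(a,c))=c\zeta$, where $\zeta:=Z(x)$. For the same reason, the term of least weight in the expansion of $\Phi_i-\Phi_i(z)$ at $z=z(a,c)$ is $(X_i-z_i)^{q_i}$.

Let $a\in\mathcal A$, and let $b=(b_i)$ satisfy $0\le b_i<q_i$. By the Chinese remainder theorem there is a polynomial $Q_{a,b}$, independent of $T$, with the following two properties. At $z=z(a,0)$ and at $z=z(a,1)$, its unique term of least weight is $\prod_i(X_i-z_i)^{b_i}$. At the other points, all its terms have larger weight than this.

Regard $Z$ for a moment as a tuple of indeterminates. Let $\mathcal J'$ be the space of expansions at $0$ and $\zeta$, truncated above $\omega$-weight $T$. Suppose that $P$ has truncated expansion $(Z-c\zeta)^e$ at $c\zeta$, and $0$ at the other point. Then the image of $Q_{a,b}P(Z)$ in $\mathcal J$ is a single monomial at $z(a,c)$, plus terms of larger weight. This monomial has exponents $b_i+q_ie_i$ in the $X_i$, and its exponents in the $Y_j$ are those of $e$. Every monomial of $\mathcal J$ arises in this way. By descending induction on the weight, the products $Q_{a,b}P(Z)$ span $\mathcal J$ whenever $P$ runs over a spanning set of $\mathcal J'$.

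\emph{Step 2: two points.} For $j\in\mathcal C$, let $\phi_j$ be the scalar multiple of $\Phi_j$ (if $j\in\mathcal B$) or of $Y_j$ (otherwise) that equals $1$ at $\zeta$. This is possible by \eqref{discord}. Let $j^*:=J_1-1$ be the last element of $\mathcal C$, and let $j'$ denote the successor of $j$ in $\mathcal C$. Put
\[
\Psi_j:=\phi_j-\phi_{j'}\quad(j\neq j^*),\qquad\Psi_{j^*}:=\phi_0(\phi_0-1).
\]
We claim that $\mathcal J'$ is spanned by the polynomials
\begin{equation}\label{family}
\phi_0^{\,c}\prod_{i\in\mathcal I\setminus\mathcal B}\Phi_i^{e_i}\prod_{j\in\mathcal C}\Psi_j^{e'_j},
\qquad c\in\{0,1\},\quad\sum_ipy_ie_i+\sum_jpy_je'_j\le T.
\end{equation}

The matrix of their Taylor coefficients is block triangular with respect to the exponents $(e_i)$. Its diagonal blocks are the corresponding matrices in the variables $\phi_j$ alone, with smaller values of $T$. So we may omit the $\Phi_i$ with $i\notin\mathcal B$.

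The weights $py_j$ increase with $j$. Hence, at $c\zeta$, the truncation is unchanged if we pass from the coordinates $\phi_j-c$ to the coordinates $\Psi_j$ ($j\ne j^*$) and $\phi_{j^*}-c$, with the same weights $py_j$. Thus $\mathcal J'$ is graded by the exponents of the $\Psi_j$ with $j\ne j^*$. By Hermite interpolation in one variable, it has the basis
\[
\phi_{j^*}^{\,t}\prod_{j\ne j^*}\Psi_j^{e'_j},\qquad
0\le t<2\Bigl(1+\Bigl\lfloor\Bigl(T-\sum_{j\ne j^*}py_je'_j\Bigr)\Big/(py_{j^*})\Bigr\rfloor\Bigr).
\]
Replacing $\phi_{j^*}$ by $\phi_0=\phi_{j^*}+\sum_{j\ne j^*}\Psi_j$ only adds terms of higher degree in the $\Psi_j$. So we again obtain a basis, and it has the same span as \eqref{family}. This proves the claim.

\emph{Step 3: degrees.} There are $m$ generators $\Phi_i$ ($i\notin\mathcal B$) and $\Psi_j$ in \eqref{family}. By \eqref{tilt} and $\rho\le\eps$, the $d$-degree of each is attained at a power of the variable $\alpha$ shown below. It equals $e^{\gamma_\alpha}d_\alpha/w_\alpha$ times the weight, $py_i$ or $py_j$, that the generator has in \eqref{family}.
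\[
\begin{array}{l|c|c}
\text{generator}&\alpha&\gamma_\alpha\\\hline
\Phi_i,\ i\notin\mathcal B&X_{i^+}\ (X_0\text{ if }i^+=M)&(i^+-i)\rho\\
\Psi_j,\ j'\in\mathcal B&X_{j'+1}&\eps+\rho\\
\Psi_j,\ j'\notin\mathcal B&Y_{j'}&\rho\\
\Psi_{j^*}&Y_0&\log2-j^*\rho\in[\rho,2\rho)
\end{array}
\]
Each variable occurs exactly once. The $\gamma_\alpha$ sum to $L+\nu\eps$ over the $X_i$, and to $\log2-\nu\eps$ over the $Y_j$. Moreover,
\[
\sum_\alpha\gamma_\alpha^2\le\nu(\eps+\rho)^2+2k\eps^2+O(\rho L)\le1.03\,\nu\eps^2+O(1/H).
\]

Consider the products of the $Q_{a,b}$ with the polynomials \eqref{family}. Since $\prod\omega_\alpha=\prod q_i\prod w_\alpha$, their number is $n(1+o(1))$. By the centroid formula, the sum of their $d$-degrees is $n\sigma(\sum e^{\gamma_\alpha}d_\alpha/w_\alpha+o(1))$. Select $n$ of them that form a basis of $\mathcal J$. By multilinearity, we can choose one monomial from each so that the determinant is still nonzero in $\F_p$. Let $E$ be the set of their exponents. Then $\Delta(E)\ne0$ and $|\bar E|\le d\cdot\bar E/W\le3m/W\le3$. Using \eqref{tilt} and $e^\gamma-1\le\gamma+0.55\gamma^2$ for small $\gamma$, we get
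\begin{align*}
d\cdot(\bar E-\bar E_0)&\le\sum_\alpha(e^{\gamma_\alpha}-1)\,d_\alpha/w_\alpha+o(1)\\
&\le L+\nu\eps+(1+\eps)(\log2-\nu\eps)+0.6\,\nu\eps^2+O(1/H)+o(1).
\end{align*}
The lemma follows.
\end{proof}

\begin{lem}\label{lower}
Let $C_1$ be sufficiently large. If $E$ has exponents of size $O(T)$, $\Delta(E)\ne0$ and $|\bar E|\le3$, then
\[
d\cdot(\bar E-\bar E_0)\ge L+(1+\eps)\log2-O(1/H)-o(1).
\]
\end{lem}
\begin{proof}
Write $\Delta=\Delta(E)$. Since $\Delta\ne0$, we have $\bar E\ge\bar E_0$ coordinatewise. Let $v$ be a place of $F$, with $|\cdot|_v$ extending a standard absolute value of $\Q$.

Suppose that each of the $2p$ points is written as $z=z'+z''$, where $z'$ takes at most $K$ different values. The identity
\[
\binom fez^{f-e}=\sum_{f'}\binom{f'}e(z'')^{f'-e}\binom f{f'}(z')^{f-f'}
\]
factors our matrix through the index set of pairs $(z',f')$. By the Cauchy--Binet formula, $\Delta$ is a signed sum of $e^{o(nT)}$ products of such terms. In each product the $n$ pairs $(z',f')$ are distinct. So the exponents $f'$ form a multiset $E'$ with multiplicities at most $K$.

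Suppose also that $|z'_\alpha|_v\le Qe^{t'_\alpha}$ and $|z''_\alpha|_v\le Qe^{t''_\alpha}$ for real vectors $t',t''$. Here $Q=1$ for finite $v$, and $Q=p^{O(1)}$ for infinite $v$. We have
\[
\binom{f'}e\binom f{f'}\le p^{|f|-|e|}(1+1/p)^{2|f|}.
\]
Therefore, for some such $E'$,
\begin{equation}\label{local}
\frac{\log|\Delta|_v}{n\sigma}\le t'\cdot(\bar E-\bar E')+t''\cdot(\bar E'-\bar E_0)+\mathcal E_v.
\end{equation}
Here $\mathcal E_v=0$ for finite $v$, while for infinite $v$,
\[
\mathcal E_v=O\bigl(L|\bar E-\bar E_0|+1/p\bigr)+o(1).
\]

Put $\ell_v:=\log|\beta|_v$. All weights are at most $2p^3$, so the polynomial growth of $g$ contributes only to $Q$. We distinguish three cases.

If $\ell_v=0$, take $t'=t''=0$. The right side of \eqref{local} is then $\mathcal E_v$.

If $\ell_v<0$, take $z'=cx$ and $z''=a\mathbf 1$, so that $K=2$. We may take $t'=|\ell_v|d^0$ and $t''=|\ell_v|(d^0-w)$. Lemma \ref{pack} with $R=p$ gives $w\cdot(\bar E'-\bar E_0)\ge L-o(1)$. Hence
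\begin{equation}\label{contract}
\frac{\log|\Delta|_v}{n\sigma}\le|\ell_v|\bigl(d^0\cdot(\bar E-\bar E_0)-L+o(1)\bigr)+\mathcal E_v.
\end{equation}

If $\ell_v>0$, then $v$ comes from an expanding embedding $\iota$. Take
\[
z'=(a+c\theta_\iota)\mathbf 1,\qquad z''=c(x-\theta_\iota\mathbf 1).
\]
By Lemma \ref{folner}, we can take $K=p(1+O(1/H))$. Put $\kappa_\alpha:=w_\alpha$ for the $m_0\le k$ variables $X_i$ with $i$ nonfree, and $\kappa_\alpha:=(1+\eps)w_\alpha$ for all other variables. By \eqref{hyp}, we may take $t'=0$ and $t''=-\ell_v\kappa$. Apply Lemma \ref{pack} to $\kappa/(1+\eps)$, with $R=2p/K$. This gives
\begin{align*}
\kappa\cdot(\bar E'-\bar E_0)&\ge(1+\eps)\bigl(\log R-m_0\log(1+\eps)\bigr)+\eps m_0-o(1)\\
&\ge(1+\eps)\log2-k\eps^2-O(1/H)-o(1).
\end{align*}
Since $k\eps^2\le1/H$, we obtain
\begin{equation}\label{expand}
\frac{\log|\Delta|_v}{n\sigma}\le-\ell_v\bigl((1+\eps)\log2-O(1/H)-o(1)\bigr)+\mathcal E_v.
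\end{equation}

Now sum over $v$, weighted by the local degrees $n_v$. The product formula for $\beta$ gives
\[
\sum_{\ell_v>0}n_v\ell_v=\sum_{\ell_v<0}n_v|\ell_v|>0.
\]
The product formula for $\Delta$, together with \eqref{contract} and \eqref{expand}, then yields
\[
L+(1+\eps)\log2\le d^0\cdot(\bar E-\bar E_0)+O\bigl(L|\bar E-\bar E_0|\bigr)+O(1/H)+o(1).
\]
It remains to take $C_1$ larger than the first implied constant.
\end{proof}

Comparing Lemmas \ref{upper} and \ref{lower} and letting $T\to\infty$, we get
\[
\nu\eps^2\ll1/H=k\delta^2\le4k\eps^2.
\]
Hence $\nu\le C_0k$ if $C_0$ is large. This proves Theorem \ref{cong}. \qed

\end{document}
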